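\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}: \emph{#2.}\smallskip\par}
\title{A Dirac theorem for all graphs, down to sublogarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dirac's theorem has been extended from complete graphs to random, pseudorandom and some geometric host graphs. We prove a version for every host. Let $G$ have $n$ vertices and maximum degree $\Delta$. If $G$ stays connected and keeps a perfect fractional matching whenever vertices and edges are deleted so that each vertex loses at most $\Delta^{1-c}+(\log\log n)^C$ neighbors, then $G$ is Hamiltonian. Here $c$ and $C$ are positive absolute constants, and no density, regularity or expansion is assumed. The theorem applies far below logarithmic degree. In particular, it describes, up to a lower order margin, the sequences $\mathbf k$ for which $G(n,p)$ is $\mathbf k$-resiliently Hamiltonian when $p$ is close to $\log n/n$, a problem raised by Lee and Sudakov.
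\end{abstract}

\section{Introduction}

A graph is \emph{Hamiltonian} if some cycle, called a \emph{Hamilton cycle}, contains all of its vertices. Recognizing such graphs is NP-complete \cite{Karp}, so much of the subject is a search for sufficient conditions. The model for these is the theorem of Dirac \cite{Dirac} that minimum degree $n/2$ suffices in a graph on $n\ge3$ vertices.

Dirac's theorem is a statement about subgraphs of $K_n$, and Sudakov and Vu \cite{SV} proposed to study it in other host graphs, under the name \emph{local resilience}. For the binomial random graph $G(n,p)$, following \cite{SV,FK,BKS}, Lee and Sudakov \cite{LS} proved that if $p\gg\log n/n$, then asymptotically almost surely (a.a.s.) all subgraphs of minimum degree at least $(1/2+o(1))np$ are Hamiltonian. Analogues are now known for the random graph process \cite{Mont,NST}, for random regular graphs \cite{CEGKO}, for pseudorandom graphs \cite{DKL}, and for powers of cycles \cite{LMSS}. Each proof depends on the randomness, the expansion or the geometry of its host.

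These results should have a common explanation. A Hamiltonian graph is connected, and it has a \emph{perfect fractional matching}, that is, nonnegative edge weights with sum one at each vertex. One expects that robust forms of these two properties are also sufficient. For dense graphs this is the content of the theory of Hamilton frameworks of Lang and Sanhueza-Matamala \cite{LSM}. Lang, M\"uyesser, Schacht and Schildkraut \cite{LMSS} view the sparse results as evidence for a general ``rough structure theory'' of this kind. The closest general results for sparse graphs are the following. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved that strong expanders are Hamiltonian. Brada\v c and Janzer \cite{BJ} did the same for regular sublinear expanders which are bipartite or far from bipartite, provided that the degree is at least a large power of $\log n$ (see also \cite{Muy}). Christoph, Hunter and Sudakov \cite{CHS} found almost spanning cycles in graphs of toughness $\omega(\log^3n)$.

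We prove the expected principle for all graphs, with only a power of $\log\log n$ as the dependence on $n$. Call a vertex set \emph{$r$-sparse} in $G$ if every vertex of $G$ has at most $r$ neighbors in it. Call $G$ \emph{$r$-robust} if $G-Z-H$ is connected and has a perfect fractional matching for every $r$-sparse set $Z$ and every subgraph $H$ of maximum degree at most $r$. Here we delete the vertices of $Z$ and the edges of $H$.

\begin{thm}\label{thm:main}
There are positive constants $c$ and $C$ such that the following holds for large $n$. If $G$ has $n$ vertices and maximum degree $\Delta$, and is $r$-robust for some $r\ge\Delta^{1-c}+(\log\log n)^C$, then $G$ is Hamiltonian.
\end{thm}

The vertex deletions and a power of $\Delta$ are both needed; see Section \ref{sec:remarks}. For a function $f\ge0$ on $V(G)$, an \emph{$f$-subgraph} is a nonempty subgraph, not necessarily spanning, in which each vertex $v$ has degree at least $f(v)$. The following corollary is immediate.

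\begin{cor}
Let $G$ be any graph on $n$ vertices with maximum degree $\Delta$, where $n$ is large, and let $r=\Delta^{1-c}+(\log\log n)^C$. If every $f$-subgraph of $G$ is connected and has a perfect fractional matching, then every $(f+2r)$-subgraph of $G$ is Hamiltonian.
\end{cor}

For $G(n,p)$ and $f=(1/2+o(1))np$ the hypothesis follows from standard edge distribution estimates, and we recover the theorem of \cite{LS}. That paper ends with a problem. A graph $G$ is \emph{$\mathbf k$-resilient}, for a sequence $\mathbf k=(k_v)$ of nonnegative integers, if $G-H$ is Hamiltonian whenever $d_H(v)\le k_v$ for all $v$. Which sequences have this property when $G=G(n,p)$ and $p$ is close to $\log n/n$? Particular families of sequences were treated in \cite{BKS,Mont,NST,CEKKO}. Since Theorem \ref{thm:main} holds at logarithmic degree, it gives a criterion for all sequences at once.

\begin{thm}\label{thm:random}
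There is a constant $c>0$ such that for $p\ge\log n/n$ and $r=(np)^{1-c}$, the graph $G=G(n,p)$ a.a.s.\ has the following property. Let $S$ be the set of vertices of degree at most $np/100$. Then $G$ is $\mathbf k$-resilient for every $\mathbf k$ such that
\begin{enumerate}[(i)]
\item $k_v\le d_G(v)-2$ for all $v\in S$, and
\item $G-S-Z-H$ is connected and has a perfect fractional matching whenever $Z$ is $r$-sparse in $G$ and $d_H(v)\le k_v+r$ for all $v$.
\end{enumerate}
\end{thm}

Condition (i) is necessary, and so is (ii) if we take $r=0$ and leave $S$ in the graph.

\bigskip
\noindent\textbf{Notation.} We write $e(X)$ for the number of edges inside $X$, $e(X,Y)$ for the number of edges between disjoint sets $X,Y$, and $N(X)$ for the union of the neighborhoods of the vertices of $X$. For a function $f$ we put $f(X)=\sum_{v\in X}f(v)$. Throughout, $d$ is a large upper bound on the degrees, asymptotic notation refers to $d\to\infty$, and $\theta=1/100$. Logarithms are natural. We ignore inessential rounding and do not optimize constants.

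\section{Properties of robust graphs}\label{sec:prop}

Our degrees are too small for union bounds over the vertices, so we use the following standard form of the local lemma (see \cite{AS}).

\begin{thm}\label{thm:lll}
Let $0<\nu\le1/2$. Suppose that each event $E$ of a finite family is determined by a set $\mathrm{vbl}(E)$ of independent variables, and that every variable $\xi$ satisfies
\[\sum_{E:\,\xi\in\mathrm{vbl}(E)}\PP(E)\,e^{2\nu|\mathrm{vbl}(E)|}\le\nu .\]
Then with positive probability none of the events occurs.
\end{thm}

By Chernoff's bound, a sum of independent variables in $[0,b]$ with mean at most $\mu$ deviates from its mean by $\eta\mu$, where $\eta\le1$, with probability at most $2e^{-\eta^2\mu/3b}$. Suppose that each estimate in a family fails with probability at most $\exp(-d^\gamma)$ for a constant $\gamma>0$, that each involves at most $y$ variables, and that each variable appears in at most $y$ estimates, where $\log y=o(d^\gamma)$. Then Theorem \ref{thm:lll} gives an outcome in which all the estimates hold. We refer to this as \emph{local concentration}.

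We use Hall's theorem and the integrality of flows freely. We also use the Mendelsohn--Dulmage theorem: if a subset of each side of a bipartite graph can be covered by a matching, then one matching covers both subsets. The next theorem collects four further results. Part (i) is the max-flow min-cut theorem in the bipartite double cover, (ii) is due to Edmonds \cite{Edm}, and (iii) to Lov\'asz \cite{Lov}. Part (iv) is the theorem of Aharoni and Berger \cite{AB} on bases in a simplicial complex, combined with Meshulam's bound \cite{Mes} for independence complexes.

\begin{thm}\label{thm:tools}
\begin{enumerate}[(i)]
\item A graph $G$ has edge weights in $[0,y]$ with sum $b(v)\ge0$ at each vertex $v$ if $b(S)-b(T)\le y\sum_{v\in S}d_{G-T}(v)$ for all disjoint $S,T$.
\item A multigraph has a perfect matching if it has a perfect fractional matching in which the edges leaving any set of odd size have total weight at least one.
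\item Let $0\le g\le f$ take even values. A multigraph $G$ has a spanning subgraph with even degrees between $g$ and $f$ if, for all disjoint $S,T$, the quantity $f(S)-g(T)+\sum_{v\in T}d_{G-S}(v)$ is at least the number of components $X$ of $G-S-T$ with $e(X,T)$ odd.
\item Let a matroid and a graph be given on the same set $\Omega$. Suppose that whenever $X\neq\emptyset$ is the complement of a flat, every subset of $X$ which contains a neighbor of each element of $X$ has size at least $2(\mathrm{rank}(\Omega)-\mathrm{rank}(\Omega\setminus X))$. Then some base of the matroid is independent in the graph.
\end{enumerate}
\end{thm}

In this section and in Section \ref{sec:proof} we work in the following setting. The constant $c>0$ is small, $\eps=d^{-c}$, and $G$ is a subgraph of a graph $\hat G$ of maximum degree at most $d$. \emph{Sparseness is measured in $\hat G$}, and $G$ is $\eps d$-robust in this sense. In particular $G$ has minimum degree more than $\eps d$. For Theorem \ref{thm:main} one can take $\hat G=G$.

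\begin{prop}\label{prop:robust}
Let $G'=G-Z-H$, where $Z$ is $\eps d/2$-sparse and $H$ has maximum degree at most $\eps d/2$.
\begin{enumerate}[(i)]
\item $G'$ has a perfect fractional matching with all weights at most $5/(\eps d)$.
\item If $V(G')$ is partitioned into $y\ge2$ parts of size at least $L$, where $L\le\eps d$, then the edges of $G'$ between different parts contain a matching of size at least $\eps Ly/32$.
\item If $S,T\subseteq V(G)$ are disjoint and each vertex of $S$ has at most $\eps^2d/100$ neighbors outside $T$ in $G$, then $|S|\le(1-\eps/4)|T|$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) An extreme perfect fractional matching is supported on disjoint edges and cycles. We can therefore find $\lfloor\eps d/4\rfloor$ of them in turn with edge-disjoint supports, and take their average.

(ii) Every cut of $G'$ with at least $L/2$ vertices on each side has at least $\eps Ld/8$ edges. Otherwise fewer than $L/2$ vertices meet more than $\eps d/2$ edges of the cut, and deleting these vertices and the remaining edges of the cut contradicts robustness. Let $X$ be the vertex set of a maximal matching between different parts, and suppose that $|X|<\eps Ly/16$. More than $y/2$ parts have at least $L/2$ vertices outside $X$, and in each such part these vertices send at least $\eps Ld/8$ edges to $X$. This gives $d|X|>\eps Ldy/16$, a contradiction.

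(iii) Let $T'$ consist of the vertices outside $S\cup T$ with more than $\eps d$ neighbors in $S$, so that $|T'|\le\eps|S|/100$. Delete all edges which meet $S$ but not $T\cup T'$. By local concentration, $V(G)$ can be split into at most $3/\eps$ sets which are $\eps d$-sparse, so we can also delete an $\eps/3$ fraction of $T\cup T'$. A perfect fractional matching of the remaining graph shows that $|S|\le(1-\eps/3)(|T|+\eps|S|/100)$, which suffices.
\end{proof}

The surplus in (iii) passes to a suitable small subset. The proof uses the container idea of Sapozhenko \cite{Sap}.

\begin{prop}\label{prop:buffer}
There are disjoint sets $R,B_0,B_1,B_2,B_3,B_4\subseteq V(G)$, with respective densities $\eps/20,\ d^{-2\theta},\ d^{-3\theta},\ d^{-3\theta},\ d^{-3\theta},\ d^{-7\theta}$, such that the following hold for $B=B_0\cup\dots\cup B_4$.
\begin{enumerate}[(i)]
\item A set of density $\rho$ in this list is $2\rho d$-sparse and contains at least $2\rho\eps d/3$ neighbors in $G$ of each vertex of $G$.
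\item If $S\subseteq B$ and $T\subseteq B_0\setminus S$, and each vertex of $S$ has at most $2\sqrt d$ neighbors in $S\cup(B_0\setminus T)$, then $|S|\le(1-\eps/10)|T|$.
\end{enumerate}
\end{prop}
\begin{proof}
Assign the vertices independently to the sets, with the densities as probabilities. Put $\delta=d^{-2\theta}$ and $\alpha=\eps^2/100$. A \emph{seed} is a nonempty set $X$ which is connected in $G^6$ and has $|N(X)|\ge\alpha d|X|$. Let $S_X$ be the set of vertices outside $N(X)$ with fewer than $\alpha d$ neighbors outside $N(X)$. Proposition \ref{prop:robust}(iii) gives $|S_X|\le(1-\eps/4)|N(X)|$. Thus
\begin{equation}\label{eq:seed}
|N(X)\cap B_0|\ge(1-\eps/100)\delta|N(X)|,\qquad |S_X\cap B|\le(1-\eps/5)\delta|N(X)|
\end{equation}
fails with probability at most $\exp(-\sqrt d|X|)$. This event involves at most $2d|X|$ vertices, all within distance two of $X$, and a given vertex is involved for at most $d^{9x}$ seeds of size $x$. Theorem \ref{thm:lll} with $\nu=1/d$ gives (i) together with \eqref{eq:seed} for all seeds.

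In (ii) we may assume that $S$ is nonempty and connected in $G^2$, since different components have disjoint neighborhoods. Starting from $X=\emptyset$, add a vertex of $S$ to $X$ as long as one has at least $\alpha d$ neighbors outside $N(X)$. In the end each vertex of $S$ is within distance two of $X$, so $X$ is a seed, and $S\subseteq S_X\cup N(X)$. Hence $|S|\le|S_X\cap B|+2\sqrt d|X|$ and $|T|\ge|N(X)\cap B_0|-2\sqrt d|X|$. As $\sqrt d|X|=o(\eps\delta|N(X)|)$, the result follows from \eqref{eq:seed}.
\end{proof}

Finally, we need a simple version of the sublinear expanders of Koml\'os and Szemer\'edi \cite{KS}.

\begin{prop}\label{prop:expander}
Every graph of average degree at least $x>0$ has a bipartite subgraph $J$ of minimum degree at least $x/8$ in which at least $x|S|/(8\log^2(20|S|))$ edges leave each set $S$ with $1\le|S|\le|J|/2$.
\end{prop}
\begin{proof}
Pass to a bipartite subgraph with at least half of the edges. Let $\phi(y)=1-1/\log(10y)$, and choose an induced subgraph $J$ of it which maximizes $\lambda=e(J)/(|J|\phi(|J|))$. Then $\lambda\ge x/4$. Comparing $J$ with $J-v$ gives $d_J(v)\ge\lambda/2$. Comparing it with $J[S]$ and $J-S$ shows that at least $\lambda|S|(\phi(2|S|)-\phi(|S|))$ edges leave $S$.
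\end{proof}

\section{Gates and absorbers}

The proof uses the absorption method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. Our absorbers have the property that Fink \cite{Fink} proved for the hypercube, restricted to a set of designated vertices.

\begin{defn}
An \emph{absorber} is a graph $A$ with a nonempty set of vertices of even size, called \emph{ports}, such that for every perfect matching $\sigma$ on the ports, regarded as a set of new edges, $A\cup\sigma$ has a Hamilton cycle containing $\sigma$.
\end{defn}

This section proves the following lemma, which is the heart of the paper. It needs no robustness.

\begin{lem}\label{lem:absorbers}
There is a constant $0<a<\theta$ such that the following holds. Let $G$ have $n$ vertices and maximum degree at most $d$, where $\log\log n\le d^{a/2}$, and let $R\subseteq V(G)$. Then there are a set $U\subseteq R$ and vertex-disjoint absorbers in $G[U]$, each with at least $\sqrt d$ ports, such that
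\begin{enumerate}[(i)]
\item $G[R\setminus U]$ has no subgraph of average degree at least $d^{1-a}$, and
\item each vertex of $G$ with at least $d^{1-a}$ neighbors in $U$ is adjacent to at least $d^{1-\theta}$ ports.
\end{enumerate}
\end{lem}

One can build an absorber out of \emph{switchers}, gadgets that merge two cycles, like the comparators in the sorting networks of \cite{KLOP,HMMP,DMMPS}. However, a switcher may need a power of $\log n$ vertices, and then the ports are far too rare for (ii). We therefore use few switchers, and place $O(\log d+\log\log n)$ layers of \emph{gates} in front of them. A gate is an even cycle, and its \emph{state} is a choice of one of its two perfect matchings. Gates cost only a bounded number of vertices per port in each layer. Random states scatter the paths that enter at the ports, and the local lemma will give states for which every cycle meets a switcher.

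\subsection{Three tools}

Suppose that a graph has maximum degree at most $y$, that $f\ge0$ is a function on its vertices, and that every subset $X$ of the support of $f$ spans at most $x|X|$ edges, where $x\le y/2$. Integrating over the level sets of $f^2$ gives $\sum_{uv}\min(f(u),f(v))^2\le x\sum_vf(v)^2$. Since also $\sum_{uv}(f(u)^2+f(v)^2)\le y\sum_vf(v)^2$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:norm}
\sum_{uv\in E}f(u)f(v)\le\sqrt{x(y-x)}\sum_vf(v)^2 .
\end{equation}

\begin{prop}\label{prop:spread}
Let a graph have layers $V_0,\dots,V_j$, with edges only between consecutive layers and with each vertex having at most two neighbors in any layer. Suppose that every set $X$ of at most $2^{j+1}$ vertices spans at most $1.2|X|$ edges. Then any $u\in V_0$ and $v\in V_j$ are joined by at most $3\cdot0.92^j\cdot2^j$ paths of length $j$.
\end{prop}
\begin{proof}
For $w\in V_i$ let $f_i(w)$ be $2^{-i}$ times the number of paths of length $i$ from $u$ to $w$. We may assume that $f_j\ne0$. Applying \eqref{eq:norm} to $\sum_if_i/\|f_i\|_2$ gives $2\sum_{i<j}\|f_{i+1}\|_2/\|f_i\|_2\le1.84(j+1)$. By the inequality of arithmetic and geometric means, $\|f_j\|_2\le(0.92(1+1/j))^j$.
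\end{proof}

\begin{prop}\label{prop:even}
Let $r\ge3$, and let a bridgeless multigraph have all degrees at most $r$, except at one vertex $*$. Then it has a spanning subgraph in which every vertex other than $*$ has degree $0$ or $2$, and every such vertex of original degree $r$ has degree $2$.
\end{prop}
\begin{proof}
Apply Theorem \ref{thm:tools}(iii). Let $f=2$, except that $f(*)$ is large. Let $g=2$ on the vertices of degree $r$ other than $*$, and $g=0$ elsewhere. With $x=2/r$ we have $g(v)\le x\,d(v)\le f(v)$ for all $v$. Hence the quantity in that theorem is at least $\sum_X\big(x\,e(X,S)+(1-x)e(X,T)\big)$, where $X$ runs over the components. A term is at least one if $e(X,T)\ge3$. The same holds if $e(X,T)=1$, because then $e(X,S)\ge1$.
\end{proof}

Next we connect sets by random walks, an approach also taken in \cite{BJ}. Call a graph \emph{$\ell$-mixing} if its lazy random walk $Q$ and stationary distribution $\pi$ satisfy $Q^\ell(u,v)\ge\pi(v)/2$ for all $u,v$.

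\begin{prop}\label{prop:walks}
Consider an $\ell$-mixing graph whose degrees differ by a factor of at most $\Lambda$. Suppose that some walks are declared good, and that from every vertex the lazy walk of length $\ell$ is good with probability at least $19/20$. Let closeness be a symmetric reflexive relation, with each vertex close to at most $b$ vertices. Let $(U_i,U_i')$ be pairs of sets of size at least $100\Lambda yb(\ell+1)^2$, with each vertex in at most $y$ of the sets. Then each $U_i$ can be joined to $U_i'$ by a union of two good walks of length $\ell$, so that no vertices used for different indices are close.
\end{prop}
\begin{proof}
For each $i$ independently, choose $z$ according to $\pi$, and run lazy walks of length $\ell$ from uniform vertices of $U_i$ and $U_i'$, conditioned to end at $z$. The law of either walk is at most twice its unconditioned law. After we condition on both being good, it is at most three times that law. Write $L=100\Lambda yb(\ell+1)^2$. Since $\sum_uQ^j(u,v)\le\Lambda$, the expected total number of visits to any vertex $v$ is at most $3(\ell+1)\Lambda y/L$. So for fixed $i$, the probabilities of being close to the walks of the other indices sum to at most $6(\ell+1)^2b\Lambda y/L=0.06$. Apply Theorem \ref{thm:lll} with $\nu=1/4$.
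\end{proof}

\subsection{Construction}

Fix constants $1\ll C_0\ll C_1\ll\dots\ll C_6\ll1/a$. Each absorber will lie in its own subgraph $J$, with $m$ vertices and a parameter $d^a\le\Lambda\le d^{10^6a}$. Put
\[D=\Lambda^{10^4},\qquad N=\Lambda^3,\qquad K=D\log m,\qquad \ell=(\Lambda\log m)^6,\]
\[h_i=\Big\lceil\frac{C_i\log K}{\log D}\Big\rceil\ \ (i=0,1,2),\qquad k=K^{C_3},\qquad \tau=C_4\log K,\qquad t=C_5\log K,\qquad s=K^{C_6}.\]
Thus $K,D^{h_0},D^{h_1},D^{h_2},k,2^\tau,2^t,s$ are all bounded powers of $K$, and each exceeds any fixed power of its predecessors that we need. The assumption on $n$ gives $t=o(\Lambda)$.

\step{1}{Hosts}

Call a walk \emph{thin} if its vertex set is $\Lambda^{13}$-sparse in $G$. A bipartite subgraph $J\subseteq G$, with a value of $\Lambda$, is a \emph{host} if
\begin{enumerate}
\item[(J1)] $J$ is $\ell$-mixing and has minimum degree at least $d/\Lambda$;
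\item[(J2)] every set $X$ of at most $s$ vertices spans at most $D^{-30}d|X|$ edges of $J$;
\item[(J3)] from any vertex, the lazy walk of length $\ell$ in $J$ is thin with probability at least $19/20$.
\end{enumerate}
We claim that every subgraph of average degree at least $d^{1-a}$ contains a host. Take $J$ from Proposition \ref{prop:expander}, with $\Lambda=8d^a$. Its conductance is $\Omega(1/(\Lambda\log^2m))$, so Cheeger's inequality gives (J1). Let $s^*=(d\log n)^{C_6}\ge s$.

Suppose first that (J2) holds with $s^*$ in place of $s$. Use the norm $\|f\|^2=\sum_vd_J(v)f(v)^2$, for which $Q$ is a positive semidefinite contraction. If $f\ge0$ is supported on at most $s^*$ vertices, then \eqref{eq:norm} gives $\|Qf\|^2\le\langle f,Qf\rangle\le0.6\|f\|^2$. Let $f_j(v)=Q^j(u,v)/d_J(v)$. Splitting $f_j$ according to whether $Q^j(u,v)>1/s^*$, we get $\|f_{j+1}\|\le0.8\|f_j\|+(s^*)^{-1/2}$. Hence $Q^j(u,v)\le6\sqrt{d/s^*}$ for $j\ge3\log s^*$. The probability that two positions of the walk which are at least $3\log s^*$ steps apart have a common neighbor in $G$ is therefore $O(\ell^2d^2\sqrt{d/s^*})=o(1)$. As $3\log s^*<\Lambda$, this proves (J3).

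Otherwise, apply Proposition \ref{prop:expander} again, inside a violating set, and take $4D^{30}$ as the new value of $\Lambda$. With the new parameters (J1) holds as before, and $\log m\le\log s^*\le\Lambda$. Thus $s\le\sqrt d$ and $\ell<\Lambda^{13}$, so (J2) and (J3) are trivial.

Take a maximal family of vertex-disjoint hosts in $G[R]$, and let $U$ be the union of their vertex sets. Then (i) of Lemma \ref{lem:absorbers} holds. From now on we describe the construction in a single host, and say so when a choice is made in all hosts at once.

\step{2}{Sparsification and classes}

There is a spanning subgraph $F\subseteq J$ with all degrees between $D/(2\Lambda)$ and $2D$ such that
\begin{equation}\label{eq:sparse}
e_F(X)\le1.1|X|\qquad\text{whenever }|X|\le s .
\end{equation}
To see this, keep each edge with probability $D/d$. If \eqref{eq:sparse} fails, then we keep a tree on $x\le s$ vertices and $y=\lceil x/10\rceil$ further edges on its vertex set. By (J2), the probabilities of such configurations through a given edge sum to at most
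\[\sum_{x\ge2}4^xd^{x-2}(10eD^{-30}d)^y(D/d)^{x-1+y}\le\frac1d\sum_{x\ge2}D^{-x}.\]
So Theorem \ref{thm:lll} with $\nu=1/d$ excludes these events along with the degree deviations. Distances now refer to $F$. By \eqref{eq:sparse}, a subgraph of $F$ of minimum degree at least three has more than $s$ vertices.

Place each vertex $v$ in at most one of $N$ \emph{classes}, choosing each class with probability $d_F(v)/(2DN)$. Give the edge $uv$ of $F$ the weight $2DN/(d_F(u)d_F(v))\le8\Lambda^5/D$. The expected weight from any vertex to any class is exactly one. By local concentration in all hosts at once, we may assume that all these weights are $1\pm1/(10N)$, and that each vertex of $G$ with at least $d^{1-a}$ neighbors in $U$ has at least $3d^{1-\theta}$ neighbors in the first classes of the hosts.

\step{3}{A reservoir}

Fix a class $W$ other than the first. It has minimum degree at least $D^{0.9}$, so by \eqref{eq:sparse} a ball of radius $h_0$ in $F[W]$ has at least $D^{h_0/2}$ vertices. Take a maximal set of vertices at mutual distance more than $2h_0$ in $F[W]$, and assign each vertex of $W$ to a nearest one, breaking ties by a fixed order. This partitions $W$ into \emph{cells}. Each cell has between $D^{h_0/2}$ and $(2D)^{2h_0+1}$ vertices and induces a graph of diameter at most $4h_0$.

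Let $\Gamma$ be a graph on the set of cells with all degrees $(1+o(1))K^{14}$ and all nontrivial eigenvalues $o(K^{14})$. A binomial random graph has these properties. Apply Proposition \ref{prop:walks} in $J$ to the pairs of cells adjacent in $\Gamma$, listing each pair twice. Here good means thin, and close means at distance at most two. For each edge of $\Gamma$ keep one of its two walks at random, and let $\Sigma$ be the set of vertices on the kept walks. Each vertex lies in $\Sigma$ with probability at most $1/2$, and the walks are unions of two thin walks. So by local concentration in all hosts at once, each vertex of $G$ with at least $d^{1-a}$ neighbors in $U$ has at least $d^{1-\theta}$ neighbors in the first classes outside the sets $\Sigma$.

Remove $\Sigma$ from all classes except $W$. A vertex has $F$-neighbors on at most one walk, so the weight from each vertex of $J$ to each class is still $1\pm1/(8N)$. In particular each vertex has at least $D^{0.9}$ neighbors in each class, and each class has at least $m/D\ge\sqrt d$ vertices. \emph{Every vertex of the first class will be a port}, which gives the numerical assertions of Lemma \ref{lem:absorbers}. We will use $O(t^2)<N$ classes in total, and rely on the following two consequences of Hall's theorem.
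\begin{enumerate}
\item[(M)] A set contained in $x$ classes can be matched into any disjoint set containing $x+1$ classes. This only needs the weights to be $1\pm1/(3N)$, so it survives the deletion of $\sqrt D$ matchings.
\item[(T)] Let $h\in\{h_1,h_2\}$. Given at most $k$ roots and $h-1$ new classes, there is a tree of depth $h$ at each root, with at least $D^{h/3}$ leaves. Its successive levels lie in the given classes and finally in $W$. The trees with their roots removed are disjoint.
\end{enumerate}
For (M), compare the weights leaving a set and entering its neighborhood. For (T), note that by \eqref{eq:sparse} any subset $X$ of a level has at least $\sqrt D|X|$ neighbors in the next class.

A walk of length $2\ell$ in $\Gamma$ gives a path in $J$ between any prescribed vertices of its first and last cells. This path has at most $K^{13}$ vertices and uses only the corresponding cells and kept walks. We call it a \emph{link}. The \emph{territory} of a cell is its union with the kept walks of its edges in $\Gamma$. Each vertex lies in at most three territories.

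\step{4}{Layers}

Call a family of edges \emph{scattered} if their mutual distances exceed $4h_2$. Given sets of at least $k/2$ edges of $F$, with no edge in more than two sets, we can choose one edge from each so as to get a scattered family. This follows from Theorem \ref{thm:lll} applied to uniform choices, since $k$ is much larger than $(2D)^{4h_2+2}$. Also, by cutting up a spanning tree, any connected subgraph of $F$ on at least $k$ vertices can be partitioned into connected \emph{blocks} with between $k$ and $3Dk$ vertices.

Suppose that a set $X$ contains $x'\ge3$ classes and is contained in $x$ classes, and let $L$ be a union of $x+1$ new classes. We construct a set $X^+\subseteq L$ containing $x'-2$ classes, and a subgraph of $F$ between $X$ and $X^+$, called a \emph{layer}. All degrees in the layer will be one or two, and the vertices of degree one will be ends of edges from one scattered family.

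Fix $x'-2$ classes of $L$. By (M) and the Mendelsohn--Dulmage theorem there are $r=\sqrt D$ edge-disjoint matchings between $X$ and $L$, each covering $X$, the fixed classes, and one further class. Taking the further classes in rotation, we get a union of minimum degree at least four. Partition it into blocks, choose a scattered family with one edge inside each block, and replace each chosen edge $uv$ by edges from $u$ and $v$ to a single new vertex $*$. The result is bridgeless. Indeed, a set avoiding $*$ and left by just one edge would have more than $s$ vertices and split at most one block. It would thus contain a whole block, and send two edges to $*$. Apply Proposition \ref{prop:even}, and delete $*$ and the isolated vertices. This gives the layer.

For $1\le j\le t$ let $X_j$ be a union of $x_j=10t+2j$ new classes, with the first class in $X_1$, and build the $j$-th \emph{outer} layer between $X_j$ and $Y_j=X_j^+$. Let $A_0$ be a union of $6t+\tau+1$ new classes, and build \emph{inner} layers between $A_{j-1}$ and $A_j=A_{j-1}^+$ for $1\le j\le\tau$. Put $X_{t+1}=A_0\cup A_\tau$. This set contains $x_{t+1}=12t+2$ classes and is contained in $x_{t+1}+3\tau$ classes.

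Call a vertex \emph{deficient} if it has degree one in some layer. Partition the union of the inner layers into blocks, treating a component with fewer than $k$ vertices as a single block. By \eqref{eq:sparse}, such a small component has a deficient vertex. Also, in each component of a layer with more than $2k$ edges, split the edges whose ends both have degree two into intervals of between $k$ and $2k$ edges. Choose a scattered family with one edge from each interval and one from each block without a deficient vertex, and delete these edges. The remaining edges of the layers are \emph{live}. Each layer now consists of cycles and nontrivial paths with at most $4k$ edges each, and
\begin{enumerate}
\item[(K)] each vertex of an inner layer is joined to a deficient vertex by live edges within its block.
\end{enumerate}

\step{5}{Gates and switchers}

We first close each path of each layer into a cycle. There are at most $Km/k$ paths, and their ends lie on the edges of $t+\tau+1$ scattered families. Use (T) to grow trees of depth $h_2$ at the ends, with separate classes for each family. Trees from one family are disjoint, so a vertex of $W$ is a leaf of at most $K$ trees.

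Define a graph $\Gamma^+$ by joining two cells if their territories are at distance at most $2h_1$. Its degrees are bounded by a fixed power of $D^{h_1}$. Apply Proposition \ref{prop:walks} in $\Gamma$, with all walks good, and with close meaning at distance at most four in $\Gamma^+$. For each path, the two sets consist of the cells which contain leaves of its two trees. We obtain links which, together with paths in the trees, close the paths into cycles. The added vertices will be called \emph{closing vertices}. The resulting cycles and the cycles already present in the layers are the \emph{gates}. They are even because $J$ is bipartite, and each has at most $6k$ vertices.

The links are at mutual distance more than $2h_1$. Delete from $\Gamma$ each cell which meets a link, and each edge whose kept walk meets a link. By the choice of closeness, a surviving cell loses edges because of at most one link, and so loses at most $2K^{13}$ edges. The remaining graph $\Gamma'$ has degrees $(1+o(1))K^{14}$ and, by interlacing, second eigenvalue $o(K^{14})$. It is therefore $\ell$-mixing. For the same reason, a ball of radius $h_1$ meets at most $K^{13}$ deleted cells.

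Let $q$ be half the number of closing vertices, rounded up, so that $1\le q\le K^{15}m/k$. In a new class, greedily choose $q$ cycles of length at most $K$ at mutual distance more than $2h_1$. This is possible because the vertices not excluded by earlier cycles always span average degree at least six, and hence a cycle of length $O(\log m)$.

We turn these even cycles into switchers by joining certain pairs of vertices with disjoint paths, to be found in a moment. Let $v_0,\dots,v_4$ be consecutive on a cycle of length more than four, and join $v_1$ to $v_3$. One perfect matching of the cycle contains $v_0v_1,v_2v_3$, and the other contains $v_1v_2,v_3v_4$. With the new path these act as an edge $v_0v_2$ and an edge $v_2v_4$, respectively, so we have in effect a cycle shorter by two. Repeat this until four \emph{terminals} $a_i,b_i,c_i,d_i$ remain on the $i$-th cycle. The resulting \emph{switcher} is spanned by an $a_ib_i$-path and a $c_id_i$-path in one state, and by a $b_ic_i$-path and a $d_ia_i$-path in the other. We also join $d_i$ to $a_{i+1}$, with indices modulo $q$, and join the closing vertices to distinct terminals among the $b_i,c_i$. If one terminal is left over, it will be a port.

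To find all these paths, group the vertices to be joined into clusters. A cluster is one of the $q$ cycles, or a link, or the set of closing vertices inside the trees at one edge of a scattered family. The clusters form $t+\tau+3$ families, and within a family they are at mutual distance more than $2h_1$. By (T), grow trees of depth $h_1$ at their vertices, again with new classes for each family. Now apply Proposition \ref{prop:walks} in $\Gamma'$ to the surviving cells that contain leaves, where two cells are close if their territories intersect. The parameters $b,y$ are bounded by a fixed power of $D^{h_0}$, so the sets are large enough. The new links are disjoint and avoid the old ones. With paths in the trees they give the required connections.

\step{6}{Joining the layers}

A \emph{thread} is a path that starts in some $X_i$ and alternates between live edges from $X_j$ to $Y_j$ and edges of $F$ from $Y_j$ to $X_{j+1}$. We call the latter \emph{joining edges}. Keep each edge of $F$ with probability $p=\Lambda^{12}/D$, obtaining $F'$. We claim that for some outcome (M) holds in $F'$ and
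\begin{enumerate}
\item[(P)] two vertex-disjoint threads with all joining edges in $F'$ use the same gate in at most $t/100+1$ layers.
\end{enumerate}
After division by $p$, the weight from a vertex to a class fails to be $1\pm1/(3N)$ with probability $e^{-\Omega(\Lambda)}$. For (P), restrict a violating pair of threads to the layers from their first to their last common gate, so that each has $u<t$ joining edges. Given these layers, there are at most $4(4D)^{u-1}$ threads through a fixed joining edge. Fix one, and fix the set of layers with common gates, in at most $2^t$ ways. We count the choices of the second thread by multiplying adjacency matrices. A live step has operator norm at most $2$, and a joining step at most $2D$. A joining step into a prescribed gate has norm at most $4\sqrt D$, by \eqref{eq:norm} and \eqref{eq:sparse} applied to the gate and its neighborhood. This leaves at most $12k(4D)^u(2/\sqrt D)^{t/100}$ choices. The pair survives with probability $p^{2u}$, so the total for one edge is at most
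\[\frac{12kt^2}{D}\Big(32\Lambda^{24}\big(2/\sqrt D\big)^{1/100}\Big)^t=o(1/D).\]
Theorem \ref{thm:lll} with $\nu=1/D$ proves the claim.

For $1\le j\le t$ choose a matching of $F'$ from $Y_j$ into $X_{j+1}$ which covers $Y_j$ and $x_j-3$ classes of $X_{j+1}$. From now on, threads use only these joining edges. The uncovered vertices of $X_2,\dots,X_{t+1}$ are called \emph{late}. They lie in $5t+3\tau\le8t$ classes, so by (M) we can match them into $X_1$, avoiding the first class.

Let $A$ consist of the gates, the switchers, the connections of Step 5, and the matchings just chosen. Its ports are the vertices of $X_1$ not matched to late vertices, and the leftover terminal if there is one. For any states of the gates and switchers, the ports have degree one and all other vertices have degree two. In particular the number of ports is even.

\subsection{Absorption}

\begin{proof}[Proof of Lemma \ref{lem:absorbers}]
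It remains to show that $A$ is an absorber. Fix a perfect matching $\sigma$ on the ports. With $\sigma$, any choice of states gives a $2$-factor. It suffices to find states of the gates for which every cycle contains a terminal. Indeed, we can then go through the switchers, changing the state of one whenever its two paths lie on different cycles. Each change merges two cycles, and since $d_i$ is joined to $a_{i+1}$, in the end all terminals lie on one cycle. Note that a cycle through a closing vertex contains a terminal.

\step{7}{States of the outer gates}

The \emph{cone} of $y\in X_{t+1}$ is the set of gates used by the live paths that start at $y$ and move monotonically through the inner layers. Two vertices of $X_{t+1}$ are \emph{related} if their cones intersect. Each is related to at most $\rho=24k4^\tau$ vertices.

Call the vertices of $X_1$ and the late vertices \emph{starts}. They are paired by $\sigma$ and by the matching of the late vertices, apart from a start that $\sigma$ may join to a terminal. Each pair contains a vertex of $X_1$. Choose the states of the outer gates independently and uniformly. Consider paired starts $u\in X_1$ and $u'$, and vertex-disjoint threads from $u$ and $u'$ that end at related vertices of $X_{t+1}$. The corresponding bad event is that all live edges of both threads are chosen.

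Give a thread with $j$ live edges the weight $2^{-j}$. By (P), a bad event has probability at most $2^{t/100+1}$ times the product of the two weights. Let $w(u,y)$ be the total weight of the threads from a start $u$ to $y\in X_{t+1}$. All row and column sums of $w$ are at most one. After the joining edges are contracted, \eqref{eq:sparse} gives the hypothesis of Proposition \ref{prop:spread}. Hence the threads with two given ends and at least $t/3$ live edges have total weight at most $\beta=3\cdot0.92^{t/3}$.

Fix a live outer edge $e$. The threads from $v$ to $y$ through $e$ have total weight at most $f(v)g(y)$, where $f$ and $g$ are the weights of the parts before and after $e$, and each of $f,g$ has sum at most one. Write $\bar v$ for the start paired with $v$. The products of weights for the bad events involving $e$ sum to at most
\[\sum_{v}\ \sum_{y,y'\text{ related}}f(v)\,g(y)\,w(\bar v,y').\]
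The terms with $v\notin X_1$ contribute at most $\rho\beta$, since then $\bar v\in X_1$ and $w(\bar v,y')\le\beta$. The terms with $v\in X_1$ also contribute at most $\rho\beta$, since either $f\le\beta$ on $X_1$ or $g\le\beta$, depending on the layer of $e$. So the probabilities of the bad events involving one gate sum to at most $12k\rho\beta2^{t/100+1}=o(1/t)$. Each event involves at most $2t$ gates. By Theorem \ref{thm:lll} with $\nu=1/(2t)$, we can fix states for which none occurs.

Now pair $y,y'\in X_{t+1}$ if their threads of chosen edges lead back to paired starts. This defines a partial matching $\sigma'$ on $X_{t+1}$, and \emph{$\sigma'$ never pairs related vertices}.

\step{8}{States of the inner gates}

A \emph{trajectory} is a sequence of directed live inner edges which moves monotonically through the layers and, on reaching $y\in X_{t+1}$, continues from $\sigma'(y)$ if this is defined. A cycle of the $2$-factor without a terminal gives a periodic trajectory of chosen edges. Let $\mu=\tau k^4$, and choose the states of the inner gates independently and uniformly. It suffices to avoid the following events, in which $e_1,\dots,e_j$ is a trajectory whose edges lie in distinct gates.
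\begin{enumerate}[(a)]
\item All of $e_1,\dots,e_j$ are chosen, and $j=\mu$.
\item All of $e_1,\dots,e_j$ are chosen, $j\le\mu$, and $e_j$ has a successor $e_{j+1}$ in the gate of $e_1$.
\end{enumerate}
Each such event has probability $2^{-j}$.

For (a), take a function $f$ on $A_0$ and extend it to the later sets, letting $f(v)$ be half the sum of $f$ over the live neighbors of $v$ in the preceding set. Expanding the squares in each layer gives
\[\sum_{v\in A_0}f(v)^2-\sum_{v\in A_\tau}f(v)^2\ \ge\ \frac12\sum_{uv\text{ live}}(f(u)-f(v))^2+\frac12\sum_{v\text{ deficient}}f(v)^2 .\]
By (K) and the Cauchy--Schwarz inequality in each block, the right side is at least $\sum_vf(v)^2/(2(3Dk)^2)$. Thus a full passage through the inner layers acts with norm at most $1-k^{-3}$, and so does a passage in the opposite direction, which is the transpose. A trajectory of length $\mu$ makes at least $k^4/3$ full passages on one side of any given edge. Therefore the events (a) involving one gate have total probability at most $12k\mu\sqrt m\,e^{-k/3}=o(1/\mu)$.

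For (b), let $\Pi$ be the matrix on directed live inner edges with entry $1/2$ from each edge to each successor. Its row and column sums are at most one. The times at which a trajectory uses $\sigma'$ are determined by its first edge, and any $\tau/2$ steps include $\tau/5$ consecutive steps without such a time. So Proposition \ref{prop:spread} shows that all entries of $\Pi^i$ are at most $\beta'=3\cdot0.92^{\tau/5}$ for $i\ge\tau/2$.

In an event (b), the trajectory $e_1,\dots,e_{j+1}$ uses $\sigma'$ at least twice. If it did not use $\sigma'$, then $e_1$ and $e_{j+1}$ would lie in different layers, and if it used $\sigma'$ once, then $\sigma'$ would pair related vertices. Hence $j>\tau$. Given $i,j$ and $e_i$, these events have total probability at most $\sum\Pi^{i-1}(e,e_i)\Pi^{j+1-i}(e_i,e')$, where the sum is over directed edges $e,e'$ in a common gate. One of the two exponents is at least $\tau/2$, so the sum is at most $12k\beta'$. The total for one gate is at most $(12k\mu)^2\beta'=o(1/\mu)$. Theorem \ref{thm:lll} with $\nu=1/(2\mu)$ completes the proof.
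\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We return to the setting of Section \ref{sec:prop}, with $c=a/10$. Both theorems of the introduction follow from the next one.

\begin{thm}\label{thm:technical}
Suppose that $G$ has $n$ vertices, with $\log\log n\le d^c$. Let $M$ be a matching of new edges on $V(G)$ whose vertex set is $\sqrt d$-sparse. Then $G\cup M$ has a Hamilton cycle containing $M$.
\end{thm}

Our task is to cover everything outside the absorbers by paths that pair up all the ports and connect all the absorbers. Two lemmas provide most of these paths.

\begin{lem}\label{lem:routes}
Let $E,W,P$ be disjoint sets, with $E$ being $x$-sparse. Suppose that $G[W]$ is $w/3$-degenerate, and that each vertex has at least $w$ neighbors in $W$ or at least $z$ neighbors in $P$, where $w,z\le d$ and $3xd\le wz$. Then there are disjoint paths from all vertices of $E$ to $P$ with interiors in $W$.
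\end{lem}
\begin{proof}
Order $W$ so that each vertex has at most $w/3$ earlier neighbors, and put $E$ before $W$. Start one unit of flow at each vertex of $E$. A vertex of $E\cup W$ with at least $w$ neighbors in $W$ divides its flow equally among the later ones. Any other vertex of $E\cup W$ divides it among its neighbors in $P$. By induction, each vertex of $W$ receives at most $2x/w\le1$. Each vertex of $P$ then receives at most $(x+2xd/w)/z\le1$. An integral flow gives the paths.
\end{proof}

The second lemma is a form of the usual construction of a linear forest from matchings between random sets; see \cite{BJ,LMSS}. Put $\zeta=d^{-4\theta}$.

\begin{lem}\label{lem:forest}
Let $V'$ and $P'$ be disjoint subsets of $V(G)$, where $V(G)\setminus V'$ is $\eps d/2$-sparse. Give the vertices of $V'$ demand two and those of $P'$ demand one. Then $G[V'\cup P']$ has a forest in which no degree exceeds the demand, and the vertices short of their demand form a $6\zeta d$-sparse set.
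\end{lem}
\begin{proof}
Take a fractional matching of $G[V'\cup P']$ from Proposition \ref{prop:robust}(i). Split the vertices randomly into two sides, and choose a random set $O$ of density $\zeta$. By local concentration, we may assume that $O$ is $2\zeta d$-sparse, and that each vertex sends weight at least $(1-\zeta/2)/2$ to the other side and at most this much to its part outside $O$. The theorems of Hall and Mendelsohn--Dulmage give a matching $M_1$ covering all vertices outside $O$.

Give each edge of $M_1$ a random rank $i\le1/\zeta$, and label its ends $(i,+)$ and $(i,-)$ in random order. Give each uncovered vertex a random label. Repeat the argument above in $G[V']$, with a new random set $O'$, between the labels $(i,+)$ and $(i+1,-)$ for every $i$. We get a matching $M_2$ which covers $V'$ except for $O'$ and the vertices labeled $(1,-)$ or $(1/\zeta,+)$, and we may take these exceptions to be $4\zeta d$-sparse. The union $M_1\cup M_2$ has no cycle, as one sees by considering an edge of $M_1$ of largest rank on it.
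\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
Take the sets of Proposition \ref{prop:buffer}, and remove $V(M)$ from them. Put $q=d^{6\theta}$ and $L=d^{15\theta}$.

\step{1}{Absorbers and cores}

Apply Lemma \ref{lem:absorbers} to $R$. By local concentration, there is a $2\zeta d$-sparse set of \emph{special} ports containing exactly $L$ ports of each absorber. Each vertex has at least $\eps^2d/80$ neighbors in $R\setminus U$, or else it is adjacent to at least $d^{1-\theta}/2$ ports that are not special. Since $B$ is $3d^{1-2\theta}$-sparse, Lemma \ref{lem:routes} gives disjoint paths, called \emph{routes}, from all vertices of $B$ through $R\setminus U$ to such ports.

Repeatedly apply Proposition \ref{prop:expander} with $x=d^{1-4\theta}$ to find disjoint subgraphs of $G[B_3]$, called \emph{cores}, until the rest of $B_3$ has no subgraph of average degree at least $x$. Lemma \ref{lem:routes} with $w=z=\eps d^{1-3\theta}/4$ gives disjoint paths, called \emph{tracks}, from all vertices of $B_4$ through $B_3$ to the cores. The cores and tracks serve only to rule out parity obstructions in Step 4.

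\step{2}{An almost spanning forest}

Let $V'$ be the set of vertices outside the absorbers, the routes and $V(M)$. Its complement is $\eps d/4$-sparse. Let $P'$ be the set of ports which are neither special nor on routes, and take a forest $\Phi$ from Lemma \ref{lem:forest}. Give demand one also to the special ports and to the vertices of $M$. The vertices short of their demand form a $10\zeta d$-sparse set, so by Hall's theorem each can be given three private neighbors in $B_1$, called its \emph{partners}. Give each other vertex of $V'\cup P'$ three neighbors in $B_2$ as partners, using no vertex more than $d^{4\theta}$ times. Such an assignment is obtained by rounding the uniform fractional one.

Each $u\in V'$ also gets two neighbors called \emph{anchors}. Match the special ports into $V'$. If $u$ is matched, let $\alpha_0(u)$ be its port, and otherwise let $\alpha_0(u)$ be its first partner. Let $\pi_0(u)$ be the absorber which contains $\alpha_0(u)$ or the end of its route. Similarly, match $L$ vertices of each core into $V'$. If $u$ is matched, let $\alpha_1(u)$ be its core vertex, and otherwise let $\alpha_1(u)$ be a neighbor in $B_4$, using no vertex more than $d^{8\theta}$ times. Let $\pi_1(u)=\dots=\pi_q(u)$ be the core which contains $\alpha_1(u)$ or the end of its track. Every absorber and every core has at least $L$ preimages.

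\step{3}{Connectors}

The \emph{resource set} of $u\in V'$ consists of $u$, its neighbors in $\Phi$, the partners of all these, and the anchors of $u$. It has at most $14$ elements, and each vertex lies in at most $5d^{8\theta}$ resource sets. Obtain $G'$ from $G[V']$ by deleting the edges whose ends have intersecting resource sets. Proposition \ref{prop:robust} applies to $G'$.

A \emph{connector} of type $i$, where $0\le i\le q$, is a pair consisting of $i$ and an edge $uv$ of $G'$ with $\pi_i(u)\ne\pi_i(v)$. We view it as an edge between $\pi_i(u)$ and $\pi_i(v)$. Each type forms a connected multigraph, and we take the direct sum of their graphic matroids. Two connectors \emph{conflict} if the resource sets of their ends meet.

Let $X$ be the complement of a flat of corank $\rho\ge1$. For some type, the components of the flat partition $V'$ into $y\ge1+\rho/(q+1)$ parts of size at least $L$, and all connectors of this type between different parts lie in $X$. By Proposition \ref{prop:robust}(ii) they include a matching of size $\eps Ly/32$. A connector conflicts with at most $140d^{8\theta}$ members of this matching, and $\eps Ly/(32\cdot140d^{8\theta})\ge2\rho$. By Theorem \ref{thm:tools}(iv) we can choose a spanning tree of each type so that no two chosen connectors conflict.

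For each chosen connector $uv$, delete the edges of $\Phi$ at $u$ and $v$. If its type is $0$, add the path $\alpha_0(u)\,u\,v\,\alpha_0(v)$. Otherwise join $u$ and $v$ to their first partners, and call them \emph{open}. Then join every vertex which is short of its demand and not open to as many of its partners as it needs. We can use distinct partners, since those in $B_1$ are private, the relevant resource sets are disjoint, and each vertex has three choices.

Together with $M$ and the routes, these edges form disjoint paths covering the ports and all vertices outside the absorbers. Their ends are the ports, the open vertices, and the set $B'\supseteq B_0\cup B_3\cup B_4$ of vertices of $B$ not used as partners. \emph{Every path has a port at one end or at both.} The numbers of ports and of open vertices are even, so $|B'|$ is even.

\step{4}{Pairing the remaining ends}

For each chosen connector $uv$ of positive type, add a \emph{virtual edge} $\alpha_1(u)\alpha_1(v)$ to $G[B']$. We show that the resulting multigraph has a perfect matching.

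Extend each virtual edge along the tracks of its ends in $B_4$ to a path between two cores. Each vertex lies on at most two of these paths. Put weight $2/q$ along each path, and add $1/d$ to each edge of $G[B']$. The weight $b(v)$ still missing at a vertex $v$ lies between $1-\eps/10$ and $1$. We can supply it by further weights of at most $1/\sqrt d$ on $G[B']$. Indeed, suppose that $S,T$ violate the condition in Theorem \ref{thm:tools}(i). Removing from $S$ the vertices with at least $\sqrt d$ neighbors in $B'\setminus T$ preserves the violation. But then Proposition \ref{prop:buffer}(ii) gives $b(S)\le|S|\le(1-\eps/10)|T\cap B_0|\le b(T)$, a contradiction.

We check the condition of Theorem \ref{thm:tools}(ii) for this perfect fractional matching. It suffices to consider a set $S$ with $3\le|S|\le|B'|/2$. If $|S|\le\sqrt d/4$, then each vertex of $S$ sends weight at least $1/2$ out of $S$. If at least $d$ edges of $G[B']$ leave $S$, we are also done. So suppose that neither holds.

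The cut divides each core into a majority and a minority. By the expansion of the cores, the minorities contain at most $d^{5\theta}$ vertices in total. Also, all but at most $d^{4\theta}$ vertices have at least $\eps d^{1-3\theta}/4$ neighbors in $B_3$ on their own side. If one side contained no majority, then its vertices in $B_3$ outside the cores would span average degree at least $d^{1-4\theta}$, which is impossible. So each of the $q$ spanning trees has an edge between cores whose majorities lie on opposite sides. At most $2d^{5\theta}\le q/2$ of the corresponding paths end in a minority. The others cross the cut, and give it weight at least one.

Add the real edges of the perfect matching to our paths. For each chosen connector $uv$ of positive type, add $\alpha_1(u)u$ and $v\alpha_1(v)$ if its virtual edge is in the matching, and add $uv$ otherwise. This creates no cycle, since each path had a port at one end. Now all paths run between ports.

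\step{5}{Absorption}

Regard the paths as the edges of a multigraph on the set of absorbers. Its degrees are even, and the connectors of type $0$ make it connected. An Euler tour pairs the ports of each absorber by temporary edges, so that these edges and the paths form one cycle. Treat the absorbers one at a time. After we delete the temporary edges of an absorber $A$, the rest of the cycle defines a perfect matching $\sigma$ on its ports. A Hamilton cycle of $A\cup\sigma$ containing $\sigma$ restores a single cycle, which now covers $A$. In the end we have a Hamilton cycle of $G\cup M$ containing $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $C=1/c$ and $d=r^{1/(1-c)}$. Then $\Delta\le d$, $\eps d=r$ and $\log\log n\le d^c$. Apply Theorem \ref{thm:technical} with $\hat G=G$ and $M=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
A.a.s.\ $G$ has maximum degree at most $d=4np$. The expected number of paths of length at most four between two vertices of $S$ is $O(n(np)^4e^{-1.8np})=o(1)$, so we may assume that there are none. Let $H$ satisfy $d_H(v)\le k_v$ for all $v$. By (i), each $v\in S$ has two neighbors in $G-H$; join them by a new edge. These edges form a matching $M$ outside $S$ whose vertex set is $2$-sparse in $G$. Take the constant in the present theorem to be half of that in Theorem \ref{thm:technical}. Then by (ii), Theorem \ref{thm:technical} applies to $G-S-H$ with $\hat G=G$. In the resulting cycle, replace each edge of $M$ by the path through the corresponding vertex of $S$.
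\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have shown that robust connectivity and robust perfect fractional matchings force a Hamilton cycle in every graph, with a margin of $\Delta^{1-c}+(\log\log n)^C$. Edge deletions alone would not be enough, as two large cliques sharing one vertex show. The term $\Delta^{1-c}$ cannot be replaced by $o(\sqrt\Delta)$. To see this, take $3r$ disjoint cliques of order $5r$, where $r\ge2$, and add $3r-1$ vertices adjacent to everything. An $r$-sparse set has at most $r+1$ vertices. After the permitted deletions the graph is connected, and each clique, with or without one added vertex, satisfies Dirac's condition. So the graph is $r$-robust and has maximum degree below $18r^2$, but it is not Hamiltonian. The best exponent of $\Delta$ thus lies between $1/2$ and $1-c$, and it would be interesting to determine it.

We do not know whether the term $(\log\log n)^C$ can be replaced by a constant. The number of vertices enters the proof only through Lemma \ref{lem:absorbers}, where the degree has to pay for the layers of gates. A version of that lemma without the assumption on $n$ would therefore settle the question.

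\end{document}
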